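\documentclass[12pt]{amsart}
\usepackage[body={17cm,21cm}]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\SA}{\textbf{(SA)}}
\newcommand{\APSA}{\textbf{(APSA)}}
\newcommand{\BA}{\mathbb A}
\newcommand{\BG}{\mathbb G}
\newcommand{\BL}{\mathbb L}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CB}{\mathcal B}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CO}{\mathcal O}
\newcommand{\CU}{\mathcal U}
\newcommand{\CX}{\mathcal X}
\newcommand{\RA}{\mathbf A}
\newcommand{\bk}{\bar k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
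\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rems}[thm]{Remarks}

\begin{document}

\title[Arithmetic purity]{Arithmetic purity of strong approximation for almost homogeneous varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth variety over a number field $k$ on which a connected linear algebraic group $G$ acts with a dense orbit $G/H$, where $H$ is connected. Let $S$ be a finite, possibly empty, set of places. For every open $U\subset X$ with $\codim(X\setminus U,X)\geqslant2$, we show that
\begin{enumerate}
\item if $X$ satisfies strong approximation off $S$, then so does $U$;
\item if $\bk[X]^\times=\bk^\times$, then $U$ satisfies strong approximation with Brauer--Manin obstruction off $S$ exactly when no non-constant regular function is bounded on $X(k_S)$.
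\end{enumerate}
No isotropy or non-compactness condition is imposed on $G$. The proof uses a sieve on the non-compact simple factors of $G$. The rest of $G$ is handled by rational curves, which we construct by deforming torsors on the projective line.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Strong approximation asks whether the rational points of a variety over a number field $k$ are dense in its adelic points, once a finite set $S$ of places is ignored. The model result concerns algebraic groups (cf. \cite[Thm.~7.12]{PR}).

\begin{thm}[Kneser--Platonov]\label{thm:KP}
A semisimple simply connected $k$-group satisfies strong approximation off $S$ precisely when none of its $k$-simple factors $G_i$ has $G_i(k_S)$ compact.
\end{thm}

Removing a divisor usually destroys this property, because it forces a smooth variety with rational points to be geometrically simply connected (Min\v chev \cite{Min}). Removing a subset of codimension two changes neither the fundamental group nor the Brauer group. This motivates the following question of Wittenberg \cite[Question~2.11]{Wit}.

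\begin{ques}\label{q:purity}
Does strong approximation off $S$ pass from a smooth variety $X$ to each open subset $U$ with $\codim(X\setminus U,X)\geqslant2$?
\end{ques}

We recall what is known for varieties with a group action. Affine spaces were settled by Wei \cite{Wei} and Cao--Xu \cite{CX}. Cao, Liang and Xu \cite{CLX} treated quasi-split semisimple simply connected groups. Building on Cao's approximation theorem \cite{Cao}, they also obtained a version with Brauer--Manin obstruction for partial equivariant compactifications of homogeneous spaces, when $S\neq\varnothing$, all invertible functions are constant and the semisimple part of the group is quasi-split. Cao and Huang \cite{CH} then treated all isotropic $k$-simple simply connected groups and, off the archimedean places, spin groups. Cao, Huang and Zhang \cite{CHZ} dealt with affine quadrics off a single place.

In all these works the semisimple part of the group satisfies the condition of Theorem \ref{thm:KP}. A variety can, however, satisfy strong approximation although the group acting on it does not, as proper varieties show when $S=\varnothing$. Here the known results concern mainly toric varieties. After work of Chen \cite{Chen} and Santens \cite{Sant}, Wei, Xu and Zhu \cite{WXZ} proved purity with Brauer--Manin obstruction off $\varnothing$ for toric varieties with $k[X]=k$. Wang \cite{Wang} extended this to certain quotients of open subsets of representations.

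In this paper we answer Question \ref{q:purity} for every $S$ and every variety having a dense orbit with connected stabilizer under a connected linear algebraic group. We also determine when such a variety satisfies strong approximation.

\subsection{Notation and terminology}
Throughout, $k$ is a number field with algebraic closure $\bk$, and $S$ is a finite set of places, \emph{possibly empty}. We write $\infty_k$ for the set of archimedean places, and $k_v$, $\CO_v$, $k(v)$ for the completion, its ring of integers and its residue field. We put $k_S:=\prod_{v\in S}k_v$ and $k_\infty:=k_{\infty_k}$. The adeles are $\RA_k=k_S\times\RA_k^S$. A dense open subset of a variety is \emph{big} if its complement has codimension at least $2$.

\begin{defi}
Let $X$ be a smooth geometrically integral $k$-variety.
\begin{enumerate}
\item $X$ satisfies \SA{} off $S$ if $X(k)$ is dense in the image of $X(\RA_k)$ in $X(\RA_k^S)$. It satisfies \SA{} \emph{with Brauer--Manin obstruction} off $S$ if $X(k)$ is dense in the image of $X(\RA_k)^{\Br(X)}$.
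\item $X$ satisfies \APSA{} off $S$, the \emph{arithmetic purity of strong approximation}, if all its big open subsets satisfy \SA{} off $S$. The version with Brauer--Manin obstruction is defined likewise.
\end{enumerate}
\end{defi}

We call such an $X$ \emph{almost homogeneous} under a connected linear $k$-group $G$, \emph{with stabilizer $H$}, if $G$ acts on $X$ with a dense open orbit $X_0\simeq G/H$. Its base point is denoted by $x_*\in X_0(k)$. A function $f\in k[X]$ is \emph{$S$-bounded} if it is bounded on $X(k_v)$ for each $v\in S$. Every function is $\varnothing$-bounded.

\subsection{Main results}
Our first theorem is the answer to Question \ref{q:purity}.

\begin{thm}\label{thm:purity}
Let $X$ be almost homogeneous with connected stabilizer. If $X$ satisfies \SA{} off $S$, then $X$ satisfies \APSA{} off $S$.
\end{thm}

The second extends the criterion of Theorem \ref{thm:KP} from groups to these varieties.

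\begin{thm}\label{thm:criterion}
Let $X$ be almost homogeneous with connected stabilizer, and assume $\bk[X]^\times=\bk^\times$. The following are equivalent:
\begin{enumerate}
\item[(i)] every $S$-bounded regular function on $X$ is constant;
\item[(ii)] $X$ satisfies \SA{} with Brauer--Manin obstruction off $S$;
\item[(iii)] $X$ satisfies \APSA{} with Brauer--Manin obstruction off $S$.
\end{enumerate}
\end{thm}

A semisimple simply connected group has only constant units and constant Brauer classes \cite[Prop.~2.6]{CTX}, and hence so does any smooth variety containing it as a dense open subset. This gives the following consequence.

\begin{cor}\label{cor:sc}
Let $G$ be semisimple simply connected, and let $X$ be a smooth $G$-variety containing $G$ as a dense orbit. Then $X$ satisfies \APSA{} off $S$ if and only if every $S$-bounded function on $X$ is constant. In particular:
\begin{enumerate}
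\item[(i)] $G$ satisfies \APSA{} off $S$ whenever it satisfies \SA{} off $S$;
\item[(ii)] every smooth equivariant compactification of $G$ satisfies \APSA{} off $\varnothing$, even if $G(k_\infty)$ is compact.
\end{enumerate}
\end{cor}

Disconnected stabilizers can be allowed as long as no orbit is removed entirely.

\begin{thm}\label{thm:disconnected}
Let $X$ be almost homogeneous under $G$, with arbitrary stabilizer. If $X$ satisfies \SA{} off $S$, then so does every big open subset $U$ with $G\cdot U=X$.
\end{thm}

\begin{rems}\hfill
\begin{enumerate}
\item Theorem \ref{thm:purity} contains the main theorems of \cite{CH}, on groups and on affine quadrics. For $S=\varnothing$, condition (i) of Theorem \ref{thm:criterion} reads $k[X]=k$. This is the hypothesis of \cite{WXZ}, where $G$ is a torus and the algebraic Brauer group suffices.
\item Theorem \ref{thm:criterion} needs the assumption on units, as is shown by $\BA^1\times\BG_{\rm m}$ minus a point over $\BQ$ \cite[Ex.~5.2]{CX}.
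\item We do not settle Question \ref{q:purity} for varieties without a dense orbit. Nor do we settle it when $H$ is disconnected and $X\setminus U$ contains an orbit. That case asks for Galois extensions with restricted inertia at almost all primes.
\end{enumerate}
\end{rems}

\subsection{Strategies and organization of the paper}
Section \ref{se:noncompact} treats the groups of Theorem \ref{thm:KP}. As in \cite{CH}, we look for a good point among many translates of one point. The torus used there is replaced by the remark that $m$ translates of a subset of codimension two lie on a hypersurface of degree $O(\sqrt m)$. Auxiliary hypersurfaces are used similarly to bound greatest common divisors in \cite{GP}. Small primes are controlled by a spectral gap, as in \cite{NS,CHZ}.

The compact factors and the central torus have too few integral points for a sieve. In Section \ref{se:curves} we construct rational curves in them, whose poles are absorbed by the boundary of $X$. The absence of bounded functions gives a stability condition, of the kind introduced for filtered vector spaces in \cite{FW}. For tori it is the positive relation between the rays of the fan used in \cite{WXZ,Wang}. (For earlier work on complete rational curves in homogeneous spaces, see \cite{BBK}.) In Section \ref{se:orbit} we move a rational point along these curves until it meets all local conditions. Section \ref{se:final} produces the starting point from the theorem of Borovoi--Demarche \cite{BD}, by the method of \cite{CX2,Cao}, and concludes.

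\subsection{Some more notation and conventions}\label{se:conv}
We write $\CX,\CU,\CG,\dots$ for integral models of $X,U,G,\dots$ outside finitely many places. A \emph{basic} open subset of $X(\RA_k^S)$ is a product of non-empty open sets $W_v\subset X(k_v)$, with $W_v=\CX(\CO_v)$ for almost all $v$. We often use the following consequence of the Lang--Weil estimate (cf. \cite[Proof of Thm.~4.5]{Con}).

\smallskip
\noindent\textbf{(LW)} \emph{A smooth surjective morphism with geometrically integral fibres is surjective on $\CO_v$-points for almost all $v$.}
\smallskip

A group is \emph{standard} if it has the form
\[G=R\rtimes(G^{\rm sc}\times C),\]
with $R$ unipotent, $G^{\rm sc}$ semisimple simply connected and $C$ a torus. We then put $G':=R\rtimes G^{\rm sc}$ and write $\tau:G\to C$ for the projection. The group of $e$-th powers in $C(k_v)$ is $C(k_v)^e$. By the Levi decomposition, every connected linear $k$-group receives an isogeny from a standard one.

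\section{Non-compact case}\label{se:noncompact}
The goal of this section is the following result.

\begin{thm}\label{thm:sieve}
Let $S\neq\varnothing$ and $N=R\rtimes G$, where $R$ is unipotent and $G$ is semisimple simply connected and satisfies \SA{} off $S$. Then $N$ satisfies \APSA{} off $S$.
\end{thm}

The variety $N$ is a product of affine lines and $k$-simple groups. The line satisfies \APSA{} off $S$, and this property passes to products \cite[Prop.~4.7]{CLX}. Indeed, if $U\subset X_1\times X_2$ is big, then so are its image in $X_1$ and its general fibre, and (LW) lets us approximate first in the image and then in a fibre.

So in the rest of this section $G\subset\mathrm{SL}_l$ is $k$-simple of dimension $d$, and $G(k_S)$ is not compact. Let $\CG$ be its closure in $\mathrm{SL}_{l,\CO_k}$, and let $\Sigma\supset S\cup\infty_k$ be a finite set outside which $\CG$ is smooth. For $g\in G(k)$ put $\mathrm{Ht}(g):=\prod_v\max_{i,j}(1,|g_{ij}|_v)$.

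\subsection{Equidistribution modulo small primes}
\begin{lem}\label{le:equi}
Let $V=\prod_{v\in\Sigma\setminus S}V_v\times\prod_{v\notin\Sigma}\CG(\CO_v)$ be a basic open set. There are $c,\delta>0$ and, for all large $n$, probability measures $\mu_n$ on $\{g\in G(k)\cap V:\mathrm{Ht}(g)\leqslant2^{cn}\}$ such that
\[\mu_n\{g:g\equiv y\bmod v\}\leqslant 2/\#\CG(k(v))\]
whenever $v\notin\Sigma$, $\#k(v)\leqslant2^{\delta n}$ and $y\in\CG(k(v))$.
\end{lem}

\begin{proof}
Write $G=\mathrm{Res}_{k'/k}G_1$ with $G_1$ absolutely almost simple, and pick a place $w$ of $k'$ above $S$ with $G_1(k'_w)$ non-compact. Give $G(k)\backslash G(\RA_k)$ volume $1$, and let $\varrho$ be the representation of $G_1(k'_w)$ by right translations on its $L^2$-space. By Clozel's theorem \cite[Thm.~3.1]{Clo}, the trivial representation is isolated in the support of $\varrho$. By Theorem \ref{thm:KP}, the invariant vectors are the constants. Hence there is a compactly supported probability measure $\eta$ on $G_1(k'_w)$ such that $\varrho(\eta)$ has norm $\theta<1$ on the orthogonal complement of the constants (cf. \cite[\S G.4]{BHV}).

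Choose continuous compactly supported product functions $\phi,\psi\geqslant0$ on $G(\RA_k)$ of integral $1$. We take their factors at $v\notin\Sigma$ to be the indicator functions of $\CG(\CO_v)$, and we require $\operatorname{supp}(\phi_v)\operatorname{supp}(\psi_v)^{-1}\subset V_v$ for $v\in\Sigma\setminus S$. For $\gamma\in G(k)$ put
\[\omega_n(\gamma):=\iint\phi(\gamma gs)\psi(g)\,d\eta^{*n}(s)\,dg.\]
If $\omega_n(\gamma)\neq0$, then $\gamma\in V$ and $\mathrm{Ht}(\gamma)\leqslant2^{cn}$ for a suitable $c$. With $\tilde\phi(g):=\sum_\gamma\phi(\gamma g)$, and similarly $\tilde\psi$, we have
\begin{equation}\label{eq:gap}
\sum_\gamma\omega_n(\gamma)=\langle\varrho(\eta)^n\tilde\phi,\tilde\psi\rangle=1+O\big(\theta^n\|\tilde\phi\|_2\|\tilde\psi\|_2\big).
\end{equation}
Let $b:=\#\CG(k(v))\leqslant\#k(v)^{l^2}$. The functions $b\phi\mathbf 1_{g_v\equiv y}$ and $b\psi\mathbf 1_{g_v\equiv1}$ also have integral $1$, and the weight attached to them is $b\,\omega_n(\gamma)\mathbf 1_{\gamma\equiv y}$. For these functions, \eqref{eq:gap} gives
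\[b\sum_{\gamma\equiv y}\omega_n(\gamma)=1+O(\theta^nb^2).\]
It remains to take $\delta$ small and to normalise $\omega_n$.
\end{proof}

\subsection{Translates of a closed subset}
\begin{lem}\label{le:translates}
Let $D\subset G$ be closed of codimension at least $2$, and let $A\subset G(k)$ be Zariski dense. There is $c'>0$ such that, for every $m\geqslant1$, one can find $a_1,\dots,a_m\in A$ and $f\in k[G]\setminus\{0\}$ with the following properties:
\begin{enumerate}
\item no point lies on more than $d$ of the sets $a_i^{-1}D$;
\item $f$ vanishes on every $a_i^{-1}D$ and has degree at most $c'\sqrt m$ in the matrix entries.
\end{enumerate}
\end{lem}

\begin{proof}
Choose the $a_i$ in turn, so that $a_i^{-1}D$ contains no irreducible component of any intersection of the earlier translates. This is a non-empty open condition on $a_i$, and it gives (1).

The functions of degree at most $r$ form a space of dimension at least $r^d/d!$, which is stable under left translations. Its image in $k[D]$ has dimension $O(r^{d-2})$. Vanishing on all the translates therefore imposes $O(mr^{d-2})$ linear conditions, whence (2).
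\end{proof}

\subsection{Proof of Theorem \ref{thm:sieve}}
Let $U=G\setminus D$ be big, let $\mathcal D$ be the closure of $D$ in $\CG$, and let $W\subset U(\RA_k^S)$ be basic. By the Lang--Weil estimate, $\epsilon_v:=\#\mathcal D(k(v))/\#\CG(k(v))$ is $O(\#k(v)^{-2})$. Enlarge $\Sigma$ so that $\sum_{v\notin\Sigma}\epsilon_v\leqslant1/4$ and $W_v=(\CG\setminus\mathcal D)(\CO_v)$ for $v\notin\Sigma$.

Choose two sets $V,V'$ as in Lemma \ref{le:equi}, with $V'_vV_v\subset W_v$ for $v\in\Sigma\setminus S$. Let $c,\delta,\mu_n$ be attached to $V$. The set $A:=G(k)\cap V'$ is Zariski dense by Theorem \ref{thm:KP}. Fix $m$, and take $a_i,f$ from Lemma \ref{le:translates}. For $g\in G(k)\cap V$, call the index $i$ \emph{bad at} $v\notin\Sigma$ if $a_ig\bmod v\in\mathcal D$. If $i$ is bad at no place, then $a_ig\in W$ and we are done. We bound the $\mu_n$-average number of bad indices, for $n$ large in terms of $m$.

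By Lemma \ref{le:equi}, the places with $\#k(v)\leqslant2^{\delta n}$ contribute at most $2m\sum\epsilon_v\leqslant m/2$. Applying the same lemma at one fixed place where $f$ vanishes on at most one eighth of $\CG(k(v))$, we get $\mu_n\{f=0\}\leqslant1/4$.

Now suppose that $f(g)\neq0$ and $\#k(v)>2^{\delta n}$. As $n$ is large, both assertions of Lemma \ref{le:translates} hold modulo $v$. So at most $d$ indices are bad at $v$, and none is unless $v$ divides $f(g)$. By the product formula, the product of the $\#k(v)$ over the places dividing $f(g)$ is $O_f(2^{cc'n\sqrt m})$. Hence at most $2cc'\sqrt m/\delta$ of these large places occur.

The average number of bad indices is thus at most
\[\frac m2+\frac m4+\frac{2dcc'}{\delta}\sqrt m.\]
The constants $c,c',\delta$ do not depend on $m$, so this is less than $m$ when $m$ is large. \qed

\section{Rational curves with prescribed poles}\label{se:curves}

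\subsection{Main result}\label{se:setup}
In this section and the next, $G$ is standard and $X$ is almost homogeneous under $G$, with arbitrary stabilizer. We assume that
\begin{equation}\label{eq:H}
\bk[X]^\times=\bk^\times\quad\text{and every $S$-bounded function on $X$ is constant.}
\end{equation}
Write $G^{\rm sc}=G_{\rm nc}\times G_{\rm c}$, where $G_{\rm c}$ is the product of the $k$-simple factors that are compact over $k_S$. Define a curve $\BL$ and groups $N,Q,P$ by
\[
\begin{array}{c|cccc}
&\BL&N&Q&P\\\hline
S=\varnothing&\BP^1&1&G&G\\
S\neq\varnothing&\BA^1&R\rtimes G_{\rm nc}&G_{\rm c}\times C&G_{\rm c}
\end{array}
\]
In both cases $\BL$ satisfies \SA{} off $S$, we have $G=N\rtimes Q$, and $P$ is a quotient of $G$. A \emph{pole} of a rational map from a curve to a variety is a point where it is not regular.

\begin{thm}\label{thm:curves}
There is an integer $e\geqslant1$ with the following property. Let $x\in X_0(k)$, let $T$ be a finite set of places, and for $v\in T$ let $O_v\subset C(k_v)$ be an open set meeting $C(k_v)^e$. Then there is $q\in Q(k(t))$, regular at $0$ and $1$, such that:
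\begin{enumerate}
\item[(a)] the elements $q(s)^{-1}q(t)$ generate $Q$ as an algebraic group;
\item[(b)] for each pole $\alpha\in\BL(\bk)$ of $q$, there is $n_\alpha\in N(k(\alpha)(t))$ such that the map $t\mapsto n_\alpha(t)q(t)x$ to $X$ is regular at $\alpha$;
\item[(c)] $\tau(q(0)^{-1}q(1))\in O_v$ for all $v\in T$.
\end{enumerate}
\end{thm}

We first note that
\begin{equation}\label{eq:inv}
\bk[X]^{\ker(G\to P)}=\bk.
\end{equation}
Indeed, for $v\in S$ the group $P(k_v)$ is compact, and $X_0(k_v)$ is a finite union of $G(k_v)$-orbits which is dense in $X(k_v)$. So a function in $k[X]$ invariant under this kernel is $S$-bounded.

\subsection{Stable families of arcs}
In this subsection and the next we work over $\bk$. An \emph{arc} is a $\bk((z))$-point. For a non-zero vector with coordinates in $\bk((z))$, let $\ord$ be the least valuation of its coordinates.

Let $\fp$ be the Lie algebra of $P$. For a linear subspace $\fw\subset\fp$, let $\det\fw\in\bigwedge^{\dim\fw}\fp$ be a generator of its top exterior power. This vector spans a $P$-stable line exactly when $\fw$ is an ideal. Given a finite family $(\gamma_a)$ of arcs of $P$, put
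\[\deg\fw:=\sum_a\ord(\gamma_a\cdot\det\fw).\]

\begin{defi}\label{def:stable}
The family $(\gamma_a)$ is \emph{stable} if:
\begin{enumerate}
\item[(i)] $\sum_a\ord\chi(\gamma_a)=0$ for every character $\chi$ of $P$;
\item[(ii)] $\deg\fw<0$ for every subspace $\fw\subset\fp$ that is not an ideal;
\item[(iii)] no non-trivial homomorphism from $P$ to $\BG_{\rm m}$ or $\BG_{\rm a}$ sends all the $\gamma_a$ to $\bk[[z]]$-points.
\end{enumerate}
\end{defi}

By (i), ideals have degree $0$. Stability is preserved by unions and by Galois conjugation. It is also preserved if each arc is multiplied on the left by an element of $P(\bk[[z]])$, or if all arcs are multiplied on the right by one element of $P(\bk)$.

\begin{lem}\label{le:stable}
There is a finite family of elements $\gamma_a\in G(\bk(z))$ such that:
\begin{enumerate}
\item each map $z\mapsto\gamma_a(z)x_*$ to $X$ is regular at $0$;
\item the images of the $\gamma_a$ in $P$ form a stable family;
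\item the cocharacters $\lambda_a$ of $C$ defined by $\langle\chi,\lambda_a\rangle=\ord\chi(\tau\gamma_a)$ span a subgroup of finite index in the cocharacter lattice $X_*(C)$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Boundary divisors.} Let $G^c$ be a compactification of $G$, and let $Y$ be the normalisation of the closure in $G^c\times X$ of the graph of $g\mapsto gx_*$. Then $G$ is open in $Y$, and $Y\to X$ is proper. Let $Y_1,\dots,Y_r$ be the prime divisors in $Y\setminus G$, let $\nu_j$ be their valuations, and put $\nu:=(\nu_1,\dots,\nu_r)$.

If $f\in\bk[G]$ satisfies $\nu(f)\geqslant0$, then $f$ is regular on $Y$, hence integral over $\CO_X$. Its minimal polynomial over $\bk(X)$ therefore has coefficients in $\bk[X]$. If $f$ comes from $P$, these coefficients are invariant under $\ker(G\to P)$. By \eqref{eq:inv} we obtain:
\begin{equation}\label{eq:nopole}
\text{every }f\in\bk[P]\text{ with }\nu(f)\geqslant0\text{ is constant.}
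\end{equation}
If $\chi$ is a character of $G$ with $\nu(\chi)=0$, the constant term of its minimal polynomial is a unit of $\bk[X]$, hence a non-zero constant. Translation by $g$ multiplies this term by a positive power of $\chi(g)$. Thus
\begin{equation}\label{eq:char}
\nu(\chi)\neq0\text{ for every non-trivial character }\chi\text{ of }G.
\end{equation}

\emph{Weights.} For a non-zero vector $w$ in a representation of $P$, let $\nu_j(w)$ be the least valuation of the coordinates of $g\mapsto gw$. Then $\nu(w\otimes w')=\nu(w)+\nu(w')$. Let $c_0$ bound the pole orders along all the $Y_j$ of the matrix entries of $g$ and $g^{-1}$ on $\bigwedge\fp$. Then $|\nu_j(\det\fw)|\leqslant c_0$, so the vectors $\nu(\det\fw)$ form a finite set. We claim that there is $\mathbf m\in\BZ_{>0}^r$ with
\begin{equation}\label{eq:weights}
\mathbf m\cdot\nu(\chi)=0,\qquad\mathbf m\cdot\nu(\det\fw)\leqslant-1
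\end{equation}
for all characters $\chi$ of $P$ and all non-ideals $\fw$.

If not, Motzkin's theorem of the alternative provides a character $\chi$, non-ideals $\fw_1,\dots,\fw_s$ (possibly repeated) and $\mathbf b\in\BZ_{\geqslant0}^r$, with $s>0$ or $\mathbf b\neq0$, such that
\[\nu(\chi)+\sum_i\nu(\det\fw_i)=\mathbf b.\]
By \eqref{eq:nopole}, the vector $\chi\otimes\det\fw_1\otimes\dots\otimes\det\fw_s$ is then invariant, and so $\mathbf b=0$. Each factor of an invariant pure tensor spans a stable line, and so $s=0$. This contradiction proves the claim.

\emph{Arcs.} For each $j$, choose a smooth open subset of $Y$ whose intersection with $Y\setminus G$ is a smooth dense open subset $Y_j^\circ$ of $Y_j$, cut out by a function $z_j$. Let $\mathscr E\subset\bk[P]$ be the finite-dimensional space spanned by the matrix entries on $\bigwedge\fp$ and by the homomorphisms $P\to\BG_{\rm a}$. The leading coefficients $(z_j^{-\nu_j(f)}f)|_{Y_j^\circ}$, for $0\neq f\in\mathscr E$, lie in a finite-dimensional space $\mathscr E_j$.

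For a large integer $n$, choose $nm_j$ points $y\in Y_j^\circ$ one after another in general position, so that every non-zero element of $\mathscr E_j$ vanishes at fewer than $\dim\mathscr E_j$ of them. (If $Y_j$ is a point, we repeat it.) Let $\gamma_y\in Y(\bk[[z]])$ be centred at $y$, with $z_j(\gamma_y)=z$. It is an arc of $G$, and $\gamma_yx_*\in X(\bk[[z]])$.

A character $\chi$ of $G$ is invertible on $G$, so $\ord\chi(\gamma_y)=\nu_j(\chi)$ for every $y$. Together with \eqref{eq:char} and \eqref{eq:weights}, this gives (3), condition (i), and condition (iii) for $\BG_{\rm m}$. For $0\neq f\in\mathscr E$ we have $\ord f(\gamma_y)\geqslant\nu_j(f)$, with equality for all but at most $\dim\mathscr E_j$ of the points. Together with \eqref{eq:nopole}, this gives (iii) for $\BG_{\rm a}$. Since $\ord(\gamma_y\det\fw)\leqslant c_0$ for every $y$, it also gives
\[\deg\fw\leqslant n\,\mathbf m\cdot\nu(\det\fw)+2c_0\sum_j\dim\mathscr E_j,\]
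and (ii) follows for large $n$.

Finally, $G$ is covered by open subsets of affine space, so $G(\bk(z))$ is dense in $G(\bk((z)))$. We replace $\gamma_y$ by an element of $G(\bk(z))$ in the open coset $G(\bk[[z]])\gamma_y$. This affects none of the three properties.
\end{proof}

\subsection{Torsors on the projective line}
\begin{prop}\label{prop:torsor}
For every stable family in $P(\bk(z))$, there are integers $n,c\geqslant1$ with the following property. Let $(\gamma_a)_{a\in I}$ be obtained by repeating each arc $n$ times, and put
\[\phi_a(t):=u_{a,1}(t-t_a)+\dots+u_{a,c}(t-t_a)^c.\]
For all $(t_a,u_{a,i})$ in a dense open subset of $\BA^{(c+1)\#I}$, there is a unique $q\in P(\bk(t))$ such that $q$ is regular on $\BP^1\setminus\{t_a\}_{a\in I}$, $q(\infty)=1$, and $q\cdot\gamma_a(\phi_a)^{-1}$ is regular at $t_a$ for each $a$. The values of $q$ generate $P$ as an algebraic group.
\end{prop}

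\begin{proof}
We may assume that $d:=\dim P>0$. Below, $\deg\fw$ refers to the family before repetition, and a dot denotes differentiation. Consider the $\bk[[z]]$-lattices
\[\Lambda_a:=\Ad(\gamma_a)^{-1}\fp[[z]]\ \subset\ \Lambda_a^+:=\Lambda_a+\bk[[z]]\,\gamma_a^{-1}\dot\gamma_a\]
in $\fp((z))$. Fix $c$ with $z^c\Lambda_a^+\subset\Lambda_a$ and $z^c\frac{d}{dz}\Lambda_a^+\subset\Lambda_a^+$ for all $a$, and let $n:=cd^2$.

Let $\mathscr P\subset\BA^{(c+1)\#I}$ be the open set where the $t_a$ are distinct and the $u_{a,1}$ are non-zero. Each $\gamma_a(\phi_a)$ is regular on a punctured Zariski neighbourhood of the section $t=t_a$ of $\mathscr P\times\BP^1$. Gluing trivial torsors by these transition functions gives a family of $P$-torsors $E_p$ on $\BP^1$, for $p\in\mathscr P$. The sections of $E_p$ are the maps $q$ of the statement, without the condition at $\infty$. Two sections differ by a morphism $\BP^1\to P$, which is constant. So the first assertion says that $E_p$ is trivial for general $p$.

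\smallskip
\textbf{Step I: Proper ideals.} We show that for each ideal $\fw\subsetneq\fp$ there is an $a$ with
\begin{equation}\label{eq:ideal}
\dot\gamma_a\gamma_a^{-1}\notin\fp[[z]]+\fw((z)),\qquad\text{that is,}\qquad\Lambda_a^+\not\subset\Lambda_a+\fw((z)).
\end{equation}
Suppose not. The matrix $M$ of $\gamma_a$ acting on $\fp/\fw$ then has $\dot MM^{-1}$ regular, so $M$ is invertible over $\bk[[z]]$. Hence every subspace containing $\fw$ has degree $\deg\fw=0$, and is an ideal by Definition \ref{def:stable} (ii). This forces $\fp/\fw$ to be abelian.

A non-zero linear form on $\fp/\fw$ can thus be written $\sum c_i\,d\chi_i+du$, where the $\chi_i$ form a basis of the characters and $u\in\Hom(P,\BG_{\rm a})$. Its value on each $\dot\gamma_a\gamma_a^{-1}$ is regular. Taking residues gives $\sum_ic_i\ord\chi_i(\gamma_a)=0$ for all $a$. By (iii), the integer vectors $(\ord\chi_i(\gamma_a))_a$ are linearly independent, so all $c_i$ vanish. Then each $u(\gamma_a)$ is regular, and $u=0$ by (iii). This is a contradiction.

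\smallskip
\textbf{Step II: A vanishing statement.} Take $\phi_a=t-t_a$. The bundle $\ad E_p$ is obtained from $\fp\otimes\CO_{\BP^1}$ by inserting the lattice $\Lambda_a$ at $t_a$, with $z=t-t_a$. Let $\CF\supset\ad E_p$ be obtained in the same way from the $\Lambda_a^+$. We claim that $H^1(\BP^1,\CF)=0$ for general $(t_a)$. The argument is modelled on the proof of the Grauert--M\"ulich theorem.

By semicontinuity we may treat the $t_a$ as indeterminates and work over $\kappa:=\bk(t_a:a\in I)$. Write $\CF=\bigoplus_{j=1}^d\CO(b_j)$ with $b_1\geqslant\dots\geqslant b_d$. Let $i<d$ be the largest index with $b_i-b_{i+1}>c$, or $i=0$ if there is none. Put $\CF_1:=\bigoplus_{j\leqslant i}\CO(b_j)$.

The lattices are defined over $\bk$. Hence the derivation $\partial_t+\sum_a\partial_{t_a}$, which kills every $t-t_a$, preserves $\CF$. For the same reason $\partial_{t_a}$ preserves $\CF$ away from $t_a$, and $\partial_{t_a}+\partial_t$ preserves it at $t_a$. By the choice of $c$, the derivation $\partial_{t_a}$ therefore maps $\CF$ into $\CF(c\cdot t_a)$. Each of the derivations $\partial_{t_a}$ and $\partial_t+\sum_a\partial_{t_a}$ thus induces an $\CO$-linear map $\CF_1\to(\CF/\CF_1)(c)$. This map vanishes by the choice of $i$.

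The generic fibre of $\CF_1$ is consequently stable under all $\bk$-derivations of $\kappa(t)$. So it equals $\fw\otimes\kappa(t)$ for some subspace $\fw\subsetneq\fp$. The image of $\ad E_p$ in $\CF/\CF_1$ has degree $n(\deg\fp-\deg\fw)=-n\deg\fw$. If $\fw$ is not an ideal, this is at least $n$. If $\fw$ is an ideal, the image has degree $0$, and it has colength at least $n$ by \eqref{eq:ideal}. In both cases
\[b_{i+1}+\dots+b_d\geqslant n=cd^2.\]
Since $b_j\leqslant b_d+cd$ for $j>i$, we get $b_d\geqslant0$. This proves the claim.

\smallskip
\textbf{Step III: Deformation to the trivial torsor.} Fix $p\in\mathscr P(\bk)$ with $\phi_a=t-t_a$ and $H^1(\CF)=0$. The tangent vectors at $p$ replace $\phi_a=z$ by $z+\varepsilon\psi_a(z)$, with arbitrary polynomials $\psi_a$ of degree at most $c$. The transition functions become $\gamma_a\cdot(1+\varepsilon\psi_a\gamma_a^{-1}\dot\gamma_a)$. The Kodaira--Spencer map is therefore, up to sign, the composite
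\[T_p\mathscr P\longrightarrow\bigoplus_a\Lambda_a^+/\Lambda_a=H^0(\CF/\ad E_p)\longrightarrow H^1(\ad E_p).\]
The first arrow is onto by the choice of $c$, and the second by Step II.

Let $\bar P$ be the quotient of $P$ by its unipotent radical. The induced family of $\bar P$-torsors also has surjective Kodaira--Spencer map at $p$, so $\mathscr P\to\mathrm{Bun}_{\bar P}(\BP^1)$ is smooth at $p$. This stack is smooth, and its connected components are indexed by $\pi_1(\bar P)$ \cite{Hof}. As the derived group of $\bar P$ is simply connected, $\pi_1(\bar P)$ is dual to the character group. By Definition \ref{def:stable} (i), our torsors lie in the component of the trivial one.

The trivial torsor is open in this irreducible component, because $H^1(\BP^1,\CO)=0$. So the $\bar P$-torsor induced by $E_p$ is trivial for general $p$. Then $E_p$ reduces to the unipotent radical, and it is trivial, again because $H^1(\BP^1,\CO)=0$.

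\smallskip
\textbf{Step IV: Generation.} Let $\fm$ be the Lie algebra of the closed subgroup generated by the values of $q$. Then $q(t)\det\fm=f(t)\det\fm$ for a rational function $f$, whose divisor has degree $n\deg\fm$. Hence $\deg\fm=0$, and $\fm$ is an ideal. Write $\gamma_a(\phi_a)=hq$, with $h$ regular at $t_a$. Since $\dot qq^{-1}$ takes values in $\fm$, we find $\dot\gamma_a\gamma_a^{-1}\in\fp[[z]]+\fm((z))$ for all $a$. By Step I, $\fm=\fp$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:curves}}
Take $\gamma_a,\lambda_a$ from Lemma \ref{le:stable}, and let $e_0$ be the index in part (3). By Noetherian induction, some quasi-finite surjection onto $X_0$ factors through the orbit map $G\to X_0$. So there is an integer $d_0$ such that each $x\in X_0(k)$ can be written $x=hx_*$ with $h\in G(L)$, where $L/k$ is Galois of degree at most $d_0$, splits $C$, and is a field of definition of the $\gamma_a$. Put $e:=e_0\cdot d_0!$. It does not depend on $x$.

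Given $x$, replace each $\gamma_a$ by $\gamma_ah^{-1}$. The $\lambda_a$ are unchanged, and now $\sigma(\gamma_a)x$ is regular at $0$ for all $\sigma\in\mathrm{Gal}(L/k)$. Apply Proposition \ref{prop:torsor} to the image in $P$ of the family of all $\sigma(\gamma_a)$, and absorb the repetitions into the index $a$.

We use parameters of the form $(\sigma t_a,\sigma\phi_a)$, where $t_a$ and $\phi_a$ are defined over $L$. These are the $k$-points of the Weil restriction of an affine space. So they can be taken general, with the $\sigma t_a$ distinct and different from $0,1$, while $t_a$ approximates any given elements of $L\otimes k_v$ for $v\in T$. By uniqueness, the resulting map $q_1$ lies in $P(k(t))$. Put
\[q_C(t):=\prod_a\mathrm N_{L/k}\big(\lambda_a(t-t_a)\big)\in C(k(t)).\]
If $S=\varnothing$, let $q:=q_1$. Then $\tau(q)=q_C$, as one sees by comparing divisors and values at $\infty$. If $S\neq\varnothing$, let $q:=(q_1,q_C)$.

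For $S=\varnothing$, property (a) is part of Proposition \ref{prop:torsor}. For $S\neq\varnothing$, the group generated surjects onto $G_{\rm c}$, and onto $C$ by Lemma \ref{le:stable} (3). Its derived group is then $G_{\rm c}\times1$, so it equals $Q$.

A pole $\alpha$ of $q$ in $\BL$ is some $\sigma t_a$, and $k(\alpha)=L$ because its conjugates are distinct. Write $\sigma(\gamma_a(\phi_a))=n\bar\gamma$, with $n\in N(L(t))$ and $\bar\gamma\in Q(L(t))$. By construction, $b:=q\bar\gamma^{-1}$ is regular at $\alpha$. With $n_\alpha:=bnb^{-1}$ we have $n_\alpha qx=b\cdot n\bar\gamma x$, which is regular at $\alpha$. This is (b).

Finally,
\[\tau(q(0)^{-1}q(1))=\prod_a\mathrm N_{L/k}\big(\lambda_a(1-t_a^{-1})\big).\]
The products $\prod_a\lambda_a(y_a)$ with $y_a\in(L\otimes k_v)^\times$ include all $e_0$-th powers in $C(L\otimes k_v)$. Their norms therefore include $C(k_v)^{e_0[L:k]}$, which contains $C(k_v)^e$. A suitable choice of the $t_a$ gives (c). \qed

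\section{General case}\label{se:orbit}
We keep the notation of \S\ref{se:setup} and the assumption \eqref{eq:H}. With $e$ as in Theorem \ref{thm:curves}, consider the open subgroups
\[\Phi_v:=G'(k_v)C(k_v)^e\subset G(k_v).\]
The next theorem combines the two preceding sections.

\begin{thm}\label{thm:orbit}
Let $U\subset X$ be a big open subset with $G\cdot U=X$, and let $W\subset U(\RA_k^S)$ be basic. If $x\in X_0(k)$ lies in $\Phi_vW_v$ for every $v\notin S$, then $G(k)x$ meets $W$.
\end{thm}

\subsection{Overview of the proof}
The problem is first turned into local conditions $\Theta_v$ on the group. Motion along the curve $q$ generates an open subgroup $M_v$ of $G(k_v)$ (\textbf{Step I}). At a split place this subgroup is so large (\textbf{Step II}) that Theorem \ref{thm:KP}, applied off that place, solves the local conditions modulo the $M_v$ (\textbf{Step III}). A general translate of the curve satisfies the conditions at almost all places (\textbf{Step IV}). We remove the remaining errors by approximation on $\BL$, and finish with Theorem \ref{thm:sieve} (\textbf{Step V}).

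\subsection{Proof of Theorem \ref{thm:orbit}}\hfill

\textbf{Step I: Local conditions.}
The group $G'(k)C(k)^e$ is Zariski dense and lies in each $\Phi_v$, so we may assume that $x\in U$. For $v\notin S$ put
\[\Theta_v:=\{g\in G(k_v):N(k_v)gx\cap W_v\neq\varnothing\}.\]
This set is open, is stable under $N(k_v)$ on both sides, and meets $\Phi_v$. An element $g\in G(k)$ with $gx\in U$ lies in $\Theta_v$ for almost all $v$. In particular, $T:=\{v\notin S:1\notin\Theta_v\}$ is finite. Let $q$ be given by Theorem \ref{thm:curves} with $O_v:=\tau(\Theta_v)$, and let $\BL^\circ\subset\BL$ be the complement of its poles.

For every place $v$ define
\[\Delta_v:=\{q(s)^{-1}q(t):s,t\in\BL^\circ(k_v)\},\qquad M_v:=N(k_v)\cdot\bigcup_{r\geqslant0}\Delta_v^r,\]
where $\Delta_v^r$ is the set of $r$-fold products. The set $\Delta_v$ is symmetric and contains $1$, so $M_v$ is a group. By (a), the map
\[\Psi:N\times(\BL^\circ)^{2r}\to G,\qquad(n,s_1,t_1,\dots,s_r,t_r)\mapsto n\prod_iq(s_i)^{-1}q(t_i)\]
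is dominant for large $r$. It is then smooth at some $k_v$-point, so $M_v$ is open. We claim that
\begin{equation}\label{eq:local}
\Theta_vM_v\cap G'(k_v)\neq\varnothing\ \text{ for all }v\notin S,\qquad\CG(\CO_v)\subset\Theta_vM_v\ \text{ for almost all }v.
\end{equation}
The first assertion is clear for $v\notin T$, and follows from (c) for $v\in T$. The second follows from (LW), applied to the projection to $G$ of the open set $\{(g,y):g\Psi(y)x\in U\}$.

\smallskip
\textbf{Step II: An auxiliary place.}
Choose a finite place $w\notin S$ such that $G^{\rm sc}\times C$ is split over $F:=k_w$, and such that all poles of $q$ on $\BP^1$ are $F$-rational. Let $\bar M$ be the image of $M_w$ in $(G^{\rm sc}\times C)(F)$. It is an open subgroup. We show that
\begin{equation}\label{eq:split}
\bar M=G^{\rm sc}(F)\times C_1,\qquad\text{with }C_1\text{ of finite index in }C(F).
\end{equation}

Let $G_i$ be a simple factor of $G^{\rm sc}_F$. If it lies in $N$, then $G_i(F)\subset\bar M$. Otherwise the $G_i$-component of $q$ is non-constant by (a), so it has a pole, which is $F$-rational. The projection of $\bar M$ to $G_i(F)$ is thus open and unbounded. By a theorem of Tits \cite{Pra}, every proper open subgroup of $G_i(F)$ is bounded, so this projection is onto. Hence $\bar M\cap G_i(F)$ is an open normal subgroup of $G_i(F)$. It is the whole group, since proper normal subgroups are central.

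In the same way, (a) shows that every non-trivial character of $C_F$ is unbounded on $\bar M$. The open group $C_1$ therefore has image of finite index in $C(F)/C(\CO_w)\simeq X_*(C)$. This proves \eqref{eq:split}.

\smallskip
\textbf{Step III: Solving the conditions modulo $M_v$.}
We show that
\begin{equation}\label{eq:dense}
\{g\in G(k):g\in\Theta_vM_v\text{ for all }v\notin S\}\ \text{ is Zariski dense in }G.
\end{equation}
Take a finite set $\Sigma\supset S\cup\infty_k\cup\{w\}$ outside which the inclusion in \eqref{eq:local} holds, and put
\[K:=\prod_{v\in\Sigma}M_v\times\prod_{v\notin\Sigma}\CG(\CO_v).\]
By \eqref{eq:local}, the set in \eqref{eq:dense} contains $G(k)\cap g'K$ for some $g'\in G'(\RA_k)$. So it is enough to prove that $G'(\RA_k)\subset G(k)K$ and that $G(k)\cap K$ is Zariski dense.

Let $\bar K$ be the image of $K$ in $(G^{\rm sc}\times C)(\RA_k)$. The open group $K$ contains the connected group $R(k_\infty)$, so $R(\RA_k)\subset R(k)K$ by strong approximation for $R$. Hence, if the image of $g\in G(\RA_k)$ lies in $\bar\gamma\bar K$ with $\bar\gamma$ rational, then $g\in\gamma K$ for some rational lift $\gamma$ of $\bar\gamma$. By \eqref{eq:split} and Theorem \ref{thm:KP} off $w$, we have $G^{\rm sc}(\RA_k)\subset G^{\rm sc}(k)\bar K$. It follows that $G'(\RA_k)\subset G(k)K$.

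Taking $g=1$ shows that $G(k)\cap K$ surjects onto $(G^{\rm sc}\times C)(k)\cap\bar K$. By strong approximation, $R(k)\cap K$ is Zariski dense in $R$, and $G^{\rm sc}(k)\cap\bar K$ is Zariski dense in $G^{\rm sc}$. For the torus, choose an open subgroup $K'$ of $\bar K\cap C(\RA_k)$ with $w$-component in $C(\CO_w)$. By the finiteness of class numbers \cite[Thm.~5.1]{PR}, a subgroup of finite index in $C_1$ lies in $C(k)K'$. So $C(k)\cap\bar K$ has image of finite index in $C(F)/C(\CO_w)$. No non-trivial character of $C_F$ is trivial on it, and it is therefore Zariski dense in $C$. This proves \eqref{eq:dense}.

\smallskip
\textbf{Step IV: General translates of the curve.}
For a pole $\alpha\in\BL(\bk)$, let $y_\alpha\in X(\bk)$ be the value of $n_\alpha qx$ at $\alpha$. There is a dense open $k$-subvariety $V_1\subset G$ such that every $h\in V_1(\bk)$ satisfies
\[hq(t)x\in U\ \text{ for all }t\in\BL^\circ(\bk),\qquad hy_\alpha\in U\ \text{ for all }\alpha.\]
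Indeed, the orbit maps $G\to X_0$ are flat, so the pairs $(h,t)$ violating the first condition form a set of dimension at most $(\dim G-2)+1$. The second condition holds on a dense open set because $G\cdot U=X$.

We claim that, for each $h\in V_1(k)$ and almost all $v$,
\begin{equation}\label{eq:spread}
hq(t)\in\Theta_v\quad\text{for all }t\in\BL(\CO_v)\cap\BL^\circ(k_v).
\end{equation}
The map $hqx$ is a morphism $\BL^\circ\to U$. The map $hn_\alpha qx$ is a morphism to $U$ from a neighbourhood of $\alpha$ in $\BL_{k(\alpha)}$, which we shrink so that it contains no other pole of $n_\alpha$. Spread out these morphisms, and let $v$ be large. If $t$ is not a pole modulo $v$, then $hq(t)x\in\CU(\CO_v)$. Otherwise Hensel's lemma gives a pole $\alpha$ and an embedding $k(\alpha)\subset k_v$ with $t\equiv\alpha\bmod v$. Then $hn_\alpha(t)q(t)x\in\CU(\CO_v)$. As $N$ is normal, \eqref{eq:spread} follows.

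\smallskip
\textbf{Step V: Moving along the curve.}
The preimage of $U$ under $g\mapsto gx$ is big in $G$, so it is big in a general fibre of $G\to Q$. Hence there is a dense open $V_2\subset G$ all of whose points $g$ satisfy
\[gx\in U,\qquad gq(0)^{-1}\in V_1,\qquad U_g:=\{n\in N:ngx\in U\}\text{ is big in }N.\]
By \eqref{eq:dense}, some $g\in V_2(k)$ lies in $\Theta_vM_v$ for all $v\notin S$. It lies in $\Theta_v$ for almost all $v$, so there is $r\geqslant0$ with
\[g\in\Theta_v\Delta_v^r\quad\text{for all }v\notin S.\]
Choose such a pair $(g,r)$ with $r$ minimal, and suppose that $r\geqslant1$.

At each of the finitely many places where $g\notin\Theta_v$, there are $s_v,t_v$ such that $gq(s_v)^{-1}q(t_v)$ lies in the open set $\Theta_v\Delta_v^{r-1}$. By weak approximation we can replace all the $s_v$ by a single $s\in\BL^\circ(k)$. We can also arrange that $h:=gq(s)^{-1}\in V_1$, since this excludes only finitely many $s$. For $v\notin S$, the open set
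\[J_v:=\{t\in\BL^\circ(k_v):hq(t)\in\Theta_v\Delta_v^{r-1}\}\]
is non-empty, because it contains $t_v$ or $s$. By \eqref{eq:spread}, it contains $\BL(\CO_v)\cap\BL^\circ(k_v)$ for almost all $v$.

Since $\BL$ satisfies \SA{} off $S$, infinitely many $t\in\BL^\circ(k)$ lie in every $J_v$. All but finitely many of them have $hq(t)\in V_2$, because $hq(s)=g\in V_2$. The pair $(hq(t),r-1)$ then contradicts minimality.

Thus $g\in\Theta_v$ for all $v\notin S$. This means that the preimage of $W$ in $U_g(\RA_k^S)$ under $n\mapsto ngx$ is a non-empty open set. It contains a point $n\in N(k)$: this is trivial if $S=\varnothing$, and follows from Theorem \ref{thm:sieve} otherwise. Then $ngx\in W$. \qed

\section{The Brauer--Manin obstruction}\label{se:final}
From now on, $X$ is almost homogeneous under an arbitrary connected linear group $G$. We fix an isogeny to $G$ from a standard group $G'\rtimes C$. Theorem \ref{thm:orbit} will be applied to this standard group, and we keep the name $\Phi_v$ for the image of $\Phi_v$ in $G(k_v)$, which is an open subgroup. In the situation of that theorem,
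\begin{equation}\label{eq:saturate}
\CX(\CO_v)\subset\Phi_vW_v\quad\text{for almost all }v.
\end{equation}
This follows from (LW), applied to the projection to $X$ of $\{(y,g,c)\in X\times G'\times C:gc^ey\in U\}$.

\subsection{Bounded functions}
\begin{lem}\label{le:necessary}
Let the stabilizer be arbitrary. Then \eqref{eq:H} holds in each of the following cases:
\begin{enumerate}
\item $\bk[X]^\times=\bk^\times$, and $X$ satisfies \SA{} with Brauer--Manin obstruction off $S$;
\item $X$ satisfies \SA{} off $S$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (2), $X_{\bk}$ is simply connected by \cite{Min}. A non-constant unit would give a non-trivial Kummer covering, so we are in case (1).

Let $A$ be the algebra of $S$-bounded functions. It is stable under $G(k)$, hence is a $G$-submodule of $k[X]$. Take $f\in A$, $x\in X_0(k)$ and a relatively compact open neighbourhood $W$ of $x$ in $X(\RA_k^S)$. The set $f(X(k)\cap W)\subset k$ is relatively compact in $\RA_k$, hence finite. By hypothesis, $f$ then takes finitely many values on the part of $W$ coming from $X(\RA_k)^{\Br(X)}$.

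If $S=\varnothing$, we can move one archimedean component of $x$ in a small open set without leaving the Brauer--Manin set. So $f$ is constant.

Let $S\neq\varnothing$ and $v\notin S$. Since $\Br(G'_{k_v})=\Br(k_v)$, we can move the $v$-component of $x$ by $G'(k_v)$ without leaving the Brauer--Manin set. So $f$ is constant on $G'x$. As $X_0(k)$ is Zariski dense, $G'$ acts trivially on $A$. Now let $f\in A\otimes\bk$ be an eigenvector of $C$. The product of its Galois conjugates is a non-zero eigenvector in $A$, for a character defined over $k$. A non-trivial character defined over $k$ is unbounded at every place, so this character is trivial. The product is therefore invariant, hence constant. So $f$ is a unit, and it is constant. Since such eigenvectors span $A\otimes\bk$, we get $A=k$.
\end{proof}

\subsection{Finding the starting point}
We use two known results.

\smallskip
\noindent\textbf{(Ha)} (Harari \cite[Thm.~2.1.1]{Har}, cf. \cite[\S13.4]{CTS}.) \emph{Let $Y_0$ be a dense open subset of a smooth geometrically integral variety $Y$, and let $b\in\Br(Y_0)\setminus\Br(Y)$. For infinitely many $v$, the class $b$ is non-zero at some point of $Y_0(k_v)\cap\mathcal Y(\CO_v)$.}
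\smallskip

Assume that $H$ is connected, and let $\pi:G\to X_0$ be the quotient map. Let $\CB$ be the group of $b\in\Br(X_0)$ such that $b(x_*)=0$ and $\pi^*b$ vanishes over $\bk$. The identity component of $G(k_\infty)$ is denoted by $G(k_\infty)^\circ$.

\smallskip
\noindent\textbf{(BD)} (Borovoi--Demarche \cite[\S3 and Thm.~1.4]{BD}.) \emph{For $b\in\CB$, $g\in G(k_v)$ and $y\in X_0(k_v)$, one has $b(gy)=(\pi^*b)(g)+b(y)$. If $G^{\rm sc}$ is split at a finite place $v_0$, then every point of $X_0(\RA_k)$ orthogonal to $\CB$ lies in the closure of $G(k_\infty)^\circ G'(k_{v_0})X_0(k)$.}

\begin{prop}\label{prop:BM}
Assume that $H$ is connected and that \eqref{eq:H} holds. Let $U\subset X$ be big and $W\subset U(\RA_k^S)$ basic. There is a finite subgroup $B\subset\Br(X)$ with the following property: if $U(k_S)\times W$ contains a point orthogonal to $B$, then $W$ meets $U(k)$.
\end{prop}

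\begin{proof}
Replacing $X$ by $G\cdot U$ changes neither \eqref{eq:H} nor, by purity, the Brauer group. So assume that $G\cdot U=X$. Fix $v_0$ as in (BD). Take a finite set $\Sigma\supset S\cup\infty_k\cup\{v_0\}$ outside which $\CG$ acts on $\CX$ and $W_v\subset\CX(\CO_v)\subset\Phi_vW_v$. The open set
\[W':=X(k_S)\times\prod_{v\in\Sigma\setminus S}\Phi_vW_v\times\prod_{v\notin\Sigma}\CX(\CO_v)\]
contains $U(k_S)\times W$. By Theorem \ref{thm:orbit}, it suffices to find a point of $X_0(k)$ in $W'$. The set $W'$ is stable under $G'(k_{v_0})$ and under a group $K=G(k_\infty)^\circ\times K_f$, with $K_f$ compact open in $G(\RA_k^{\infty_k})$. By (BD), it therefore suffices to find a point of $W'\cap X_0(\RA_k)$ orthogonal to $\CB$.

For $b\in\CB$, pairing with $\pi^*b$ is a character $\chi_b$ of $G(\RA_k)$, trivial on $G(k)$ and on $G(k_\infty)^\circ$. We claim that
\[\CB_0:=\{b\in\CB:\chi_b(K)=0\}\]
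is finite. As $G(k)\backslash G(\RA_k)/K$ is finite \cite[Thm.~5.1]{PR}, only finitely many characters $\chi_b$ arise from $\CB_0$. If $\chi_b=0$, then by (Ha) the class $\pi^*b$ extends to a smooth compactification of $G$. The Brauer group of this geometrically rational variety is finite modulo constants. Finally, $\ker\pi^*$ is a quotient of the finite group $\mathrm{Pic}(H)$ \cite[Prop.~6.10]{San}. This proves the claim. Put $B:=\CB_0\cap\Br(X)$.

Let $(x_v)\in W'$ be orthogonal to $B$. After moving finitely many components slightly and replacing all the others by $x_*$, we may assume that $(x_v)\in X_0(\RA_k)$. It then defines a character of the finite group $\CB_0/B$. For large $v$, each point of $X_0(k_v)\cap\CX(\CO_v)$ also defines such a character. By (Ha), the characters obtained in this way for infinitely many $v$ generate the dual of $\CB_0/B$. Changing finitely many components, we can thus make $(x_v)$ orthogonal to $\CB_0$ while staying in $W'$.

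Now $(x_v)$ defines a character of $\CB/\CB_0$. The continuous homomorphism $K\to\Hom(\CB/\CB_0,\BQ/\BZ)$ has compact image with trivial annihilator, so it is surjective. By the formula in (BD), some $K$-translate of $(x_v)$ is orthogonal to all of $\CB$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:criterion}}
Proposition \ref{prop:BM} gives (i)$\Rightarrow$(iii). The implication (iii)$\Rightarrow$(ii) is trivial, and (ii)$\Rightarrow$(i) is Lemma \ref{le:necessary}. \qed

\subsection{Proof of Theorem \ref{thm:purity}}
By Lemma \ref{le:necessary}, condition \eqref{eq:H} holds. Let $U$ be big, let $W\subset U(\RA_k^S)$ be basic, and let $B$ be as in Proposition \ref{prop:BM}. Choose a finite set $\Sigma\supsetneq S$, containing $\infty_k$, such that for $v\notin\Sigma$ we have $W_v\subset\CX(\CO_v)$ and $B$ vanishes on $\CX(\CO_v)$.

As $X$ satisfies \SA{} off $S$, some $y\in X(k)$ lies in $W_v$ for $v\in\Sigma\setminus S$ and in $\CX(\CO_v)$ for $v\notin\Sigma$. In particular $y\in U(k)$. Replace its components outside $\Sigma$ by arbitrary points of $W_v$. The result lies in $U(k_S)\times W$ and is still orthogonal to $B$. Hence $W$ meets $U(k)$. \qed

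\subsection{Proof of Theorem \ref{thm:disconnected}}
Again \eqref{eq:H} holds by Lemma \ref{le:necessary}. Let $W\subset U(\RA_k^S)$ be basic, and shrink one factor $W_v$ so that it lies in $X_0(k_v)$. By \eqref{eq:saturate} and \SA{} for $X$, there is $x\in X(k)$ lying in $\Phi_vW_v$ for all $v\notin S$. Then $x\in X_0(k)$, and Theorem \ref{thm:orbit} applies. \qed

\end{document}
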